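\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\SP{\mathbf{P}}
\def\SQ{\mathbf{Q}}
\def\SC{\mathbf{C}}
\def\SZ{\mathbf{Z}}
\def\CO{\mathcal{O}}
\DeclareMathOperator{\Bk}{Bk}
\DeclareMathOperator{\Pic}{Pic}

\title{On rational cuspidal plane curves with at least two cusps\\
in zero and positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study rational cuspidal plane curves with at least two cusps over an
algebraically closed field. Suppose that the characteristic exceeds an absolute
constant and divides none of certain discriminants of the resolution graph.
We prove that the curve then lifts to characteristic zero. We determine the
multiplicity sequences of its cusps, in characteristic zero as well, with no
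restriction on the degree or on the self-intersection number of the strict
transform. Neither assumption on the characteristic can be omitted.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Fix an algebraically closed field $k$ of characteristic $p\ge0$.
An irreducible curve $C\subset\SP^2_k$ is \emph{cuspidal} if all its singular
points are unibranch. Its \emph{numerical data} is the list of the multiplicity
sequences of these cusps. We drop the final 1's and write $m_r$ for $m$ repeated
$r$ times.

Throughout, $C$ is a rational cuspidal curve of degree $d$ with $c\ge2$ cusps.
Let $\sigma:V\to\SP^2$ be its minimal embedded resolution, $D$ its reduced total
transform and $C'$ its strict transform. Let $L_1,\dots,L_c$ be the exceptional
curves which meet $C'$. A component of $D$ is \emph{branching} if it meets at
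least three others. The \emph{discriminant} of a reduced divisor is the
determinant of minus its intersection matrix.

We say that $p$ is \emph{good} for $C$ if, for every sum $S$ of branching
components which includes $L_1,\dots,L_c$, each connected component of $D-S$ has
non-zero discriminant in $k$. For instance, if the cusps have the types
$x^{a_j}=y^{b_j}$, the condition says that $(C')^2\prod a_jb_j\ne0$ in $k$.
For $p=0$ it says that $(C')^2\neq0$. By \cite{T1,T2,W}, this happens exactly
when $\SP^2\setminus C$ has logarithmic Kodaira dimension two.

\begin{theorem}\label{thm1}
There exists an absolute constant $p_0$ with the following property.
Suppose that $p$ is good for $C$, and that $p=0$ or $p>p_0$. Then
\[
H^0(V,2K_V+D)=0,\qquad H^2(V,T_V(-\log D))=0 .
\]
If $p>0$, then $(V,D)$ lifts to characteristic zero.
If $p=0$, then no positive multiple of $2K_V+D$ is effective.
\end{theorem}

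This leads to the following classification.

\begin{theorem}\label{thm2}
Under the assumptions of Theorem~\ref{thm1}, the numerical data of $C$ appears in
the table below, where $a,a',\gamma\ge1$ and $b\ge2$.
\begin{center}\small
\def\arraystretch{1.3}
\begin{tabular}{c|l|l}
No. & Numerical data & Degree\\ \hline
1&$\{(\gamma(ab-1)+b,(ab-1)_\gamma,b_{a-1},b-1),\ ((ab)_{\gamma+1},b_a)\}$&$(\gamma+1)ab+b-\gamma$\\
2&$\{(\gamma ab+b,(ab)_\gamma,b_a),\ ((ab+1)_{\gamma+1},b_a)\}$&$(\gamma+1)ab+b+1$\\
3&$\{((ab+1)_\gamma,ab-b+1,b_{a-1}),\ (\gamma ab,(ab)_\gamma,b_a)\}$&$(\gamma+1)ab+1$\\
4&$\{((ab+b)_\gamma,ab,b_a),$&$(\gamma+1)(ab+b)-\gamma$\\
 &$\quad(\gamma(ab+b-1),(ab+b-1)_\gamma,b_a,b-1)\}$&\\
5&$\{((4a+2)_2,4_a,2_2),\ (4a+4,4a,4_a)\}$&$8a+6$\\
6&$\{(4a+2,4a-2,4_{a-1},2_2),\ ((4a)_2,4_a)\}$&$8a+2$\\
7&$\{(b_4),\ (2_b)\}$&$2b+1$\\
8&$\{(3b,3_b),\ (4_b,2_3)\}$&$3b+4$\\
9&$\{((2b)_3,2_b),\ (2b,2_b)\}$&$4b+1$\\
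10&$\{(6_2,3_2),\ (8,4_2,2_2)\}$&$14$\\ \hline
11&$\{(a+a'),\ (2_a),\ (2_{a'})\}$&$a+a'+2$\\
12&$\{(2b,2_b),\ (3_b),\ (2)\}$&$2b+3$\\
13&$\{(3b,3_b),\ (4_b,2_2),\ (2)\}$&$3b+4$\\
14&$\{(2_2),\ (2_2),\ (2_2)\}$&$5$\\ \hline
15&$\{(2_3),\ (2),\ (2),\ (2)\}$&$5$
\end{tabular}
\end{center}
\end{theorem}

Both assumptions on $p$ are needed.

\begin{theorem}\label{thm3}
\textup{(i)} For every $p\ge7$ there is a rational cuspidal curve of degree $p$
with $p-2$ cusps.

\textup{(ii)} For $p=13$ there is a rational cuspidal curve of degree $8$ with
numerical data $\{(3_5),(3_2)\}$. The prime $13$ is good for it, and it does not
lift to characteristic zero.
\end{theorem}

For $k=\SC$, Tono \cite{T1} proved that a bicuspidal curve has $(C')^2\le0$, and
found the numerical data of the curves with $(C')^2=-1$. They are those in
rows 1--4 with $\gamma=1$. Palka and Pe\l ka \cite{PP1,PP2} obtained the whole
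table over $\SC$, and realized its entries, under the hypothesis that no multiple
of $2K_V+D$ is effective. That hypothesis is Palka's Negativity Conjecture
\cite{P}. Koras and Palka \cite{KP} proved $c\le4$ over $\SC$ unconditionally.
These works depend on the logarithmic Bogomolov--Miyaoka--Yau inequality, which
is not available in positive characteristic. Our proof of Theorem~\ref{thm1} does
not use it. A specialization argument from $\SC$ would exclude a set of primes
depending on $d$, whereas Theorem~\ref{thm2} applies to all degrees in a fixed
characteristic.

We work on a minimal model for $2K_V+D$, an idea due to Palka \cite{P}.
Logarithmic deformations were brought into the subject by Flenner and Zaidenberg
\cite{FZ}. We regard an element dual to an obstruction as a foliation, and we
control it by the residue argument of Camacho and Sad \cite{CS,Ca}.
The constant $p_0$ is defined by finitely many determinants, which we have not
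computed. We do not treat unicuspidal curves, nor do we decide which entries of
the table occur for a given $p>0$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Let $Y$ be a smooth projective rational surface with canonical class $K$.
We write $e$ for the ($\ell$-adic) Euler characteristic.
The function $\chi(L)=1+L(L-K)/2$ satisfies
\begin{equation}\label{eq:rr}
\chi(L+L')=\chi(L)+\chi(L')+LL'-1,\qquad \chi(L)+\chi(K+L)=L^2+2 .
\end{equation}
If $L\ne0$ is effective, then $\chi(L)\le h^0(L)$ and $\chi(K+L)\le h^0(K+L)$.
We often use the Hodge index theorem in the following form: non-zero classes in
the closed positive cone satisfy $LL'\ge\sqrt{L^2L'^2}$, with equality only if
they are proportional.

Let $B$ be a reduced divisor. For a component $\Gamma$ put
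$\beta_B(\Gamma)=\Gamma(B-\Gamma)$. Then
\begin{equation}\label{eq:adj}
(2K+B)\Gamma=4p_a(\Gamma)-4-\Gamma^2+\beta_B(\Gamma).
\end{equation}
A \emph{tip} is a smooth rational component with $\beta_B=1$. A \emph{twig} is a
chain of smooth rational components which starts with a tip and whose other
members have $\beta_B=2$. It is \emph{admissible} if all its self-intersection
numbers are at most $-2$. The \emph{bark} $\Bk T$ of an admissible twig $T$ is the
$\SQ$-divisor on $T$ which meets the tip in $-1$ and the other components of $T$
in $0$. Its coefficients lie in $(0,1)$.

The next lemma is a form of Ramanujam's vanishing theorem (cf.~\cite{E}).

\begin{lemma}\label{lem:van}
Let $L$ be an effective big divisor whose Zariski decomposition $P+\Theta$ has
$\lfloor\Theta\rfloor=0$. Then $h^0(K+L)=\chi(K+L)$.
\end{lemma}
\begin{proof}
Since $H^1(\CO_Y)=0$, it suffices to show $h^0(\CO_L)=1$.
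Take $0<A\le L$ maximal with $h^0(\CO_A)=1$, and suppose $A\ne L$.
Then $A\Gamma\le0$ for every component $\Gamma$ of $L-A$.
Let $\Theta'$ be the part of $\Theta$ supported on $L-A$.
The divisors $X'=L-A-\Theta'$ and $X=P-X'$ are effective and non-zero, and
$XX'\le0$. The index theorem gives $XX'\ge(XP)(X'P)/P^2$, with equality only if
$X$ and $X'$ are proportional to $P$. So $XX'>0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:conn}
Let $B$ be connected and reduced, with $g=p_a(B)\ge2$ and $K+B$ big. Suppose that
its twigs are admissible and that $AB\ge2$ for every $(-1)$-curve
$A\not\subset B$. Then $h^0(2K+B)=\chi(2K+B)$. Moreover, if $K+B\sim N+G$ with
$N,G$ effective and non-zero, then $NG\ge1$.
\end{lemma}
\begin{proof}
Let $T$ be the sum of the maximal twigs and put $P=K+B-\Bk T$. The negative part
of $K+B$ contains $\Bk T$, and $P$ is non-negative on the components of $B$.
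Suppose $PA<0$ for a curve $A$. Then $A+T$ is negative definite and $A$ is a
$(-1)$-curve. Remove tips from $B+A$ repeatedly and call the result $B_0$.
It contains $A$ because $AB\ge2$, and $K+B_0$ is non-negative on its components.
Write $K+B_0-P=X-X'$, where $X,X'$ are effective without common components.
Then $X\neq0$ is supported on $B_0\cap(A+T)$, and $X$ is non-negative on each of
its components. This contradicts negative definiteness. So $P$ is nef, and
Lemma~\ref{lem:van} gives the first assertion.

Put $h=h^0(2K+B)$ and suppose $NG\le0$. By \eqref{eq:rr},
\[
\chi(N)+\chi(G)\ge g+1,\qquad \chi(K+N)+\chi(K+G)\ge h+1 .
\]
The summands are at most $g$ and $h$ respectively, so all four are positive.
Hence $N^2,G^2\ge0$ and $N^2+G^2>0$. This forces $NG>0$, a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{The resolution graph}\label{sec:res}
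We write $E$ for $C'$ and for its images on other surfaces. Let $H$ be the
pull-back of a line and $Q_j$ the exceptional divisor over the $j$-th cusp. Put
$Q=\sum Q_j$. The class $H$ and the components of $Q$ form a basis of $\Pic V$.
In particular, a $\SQ$-divisor on $Q$ whose class is integral has integral
coefficients. We refer to this as \emph{primitivity}.

The curve $L_j$ is the only $(-1)$-curve in $Q_j$. The divisor $Q_j-L_j$ has two
connected components, which we call \emph{arms}. Their discriminants are coprime.
A point blown up by $\sigma$ is \emph{satellite} if it lies on two exceptional
curves, and \emph{free} otherwise. It is \emph{proximate} to the exceptional
curves on which it lies. A \emph{block} is a maximal run of consecutive satellite
points. The branching components in $Q_j$ are the curves of the last points of
the blocks. A $(-2)$-tip of $D$ is the curve of a free point, and its neighbour
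is the curve of the next point.

Let $s_j$ be the number of satellite points over the $j$-th cusp. Then
\begin{equation}\label{eq:sat}
K_VQ_j=s_j-1,\qquad (2K_V+D)Q_j=s_j-2 .
\end{equation}
The cusps with $s_j=1$ are $(2_r)$. Those with $s_j=2$ are $(3_r)$, $(3_r,2)$ and
$(4_r,2_l)$ with $l\ge2$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Foliations}
For a reduced divisor $B$ on $Y$, let $\Omega(B)$ denote the dual of the sheaf of
vector fields tangent to $B$. It is locally free of rank two with determinant
$K+B$. If $B$ is an SNC-divisor, then $\Omega(B)=\Omega^1_Y(\log B)$ and
$c_2(\Omega(B))=e(Y\setminus B)$. The Riemann--Roch theorem gives
\begin{equation}\label{eq:chi}
\chi(\Omega(B)\otimes K)=\chi(2K+B)+1-c_2(\Omega(B)).
\end{equation}
Suppose that $B$ can be made an SNC-divisor by blowing up double and triple
points of its successive reduced total transforms. These blow-ups preserve
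$\chi(2K+B)$. Taking the direct image of a sheaf and then its reflexive hull does
not lower $\chi$. Hence in this situation
\begin{equation}\label{eq:c2}
c_2(\Omega(B))\le e(Y\setminus B).
\end{equation}

By a \emph{foliation} we mean a non-zero rational 1-form up to a rational factor.
It determines a saturated subsheaf $\CO(N)\subset\Omega(B)$. We put
\[
G=K+B-N,\qquad Z=K+N .
\]
The dual vector field is a section of $\Omega(B)^\vee\otimes G$ with isolated
zeros. If the foliation comes from a section of $\Omega(B)\otimes K$, then $Z$ is
the divisorial part of the zeros of that section. The classes $N,G,Z$ are
compatible with direct images under birational morphisms. We have
\begin{equation}\label{eq:NG}
NG\le c_2(\Omega(B)),\qquad GB=2\chi(G)-2+NG .
\end{equation}
The first relation is an equality if and only if $\CO(N)$ is a subbundle.
Since $\Omega(B)\otimes\CO(-B)\subset\Omega^1_Y$ has no sections, we have
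$h^2(G)=h^0(N-B)=0$, and likewise $h^2(\Omega(B))=0$.

\begin{lemma}\label{lem:graph}
Let $B$ be a connected SNC-divisor with rational components. Given a foliation,
let $S$ be the sum of the components $\Gamma$ with $N\Gamma>0$. These are
branching and satisfy $G\Gamma\ge0$. We have
\[
GB\ \ge\ \#S+p_a(B)-1+\sum_T\bigl(p_a(T)-1-NT\bigr),
\]
where $T$ runs over the connected components of $B-S$. A summand is negative only
if $T$ is a tree on which $N$ is numerically trivial, and it then equals $-1$.
The discriminant of such a tree vanishes in $k$.
\end{lemma}

We call these trees \emph{degenerate} and denote their number by $\nu$.

\begin{proof}
Let $\omega$ be the given section of $\Omega(B)\otimes\CO(-N)$. Its residue along
$\Gamma\subset S$ is a section of a line bundle of negative degree, so it
vanishes. Thus $\omega|_\Gamma$ is a non-zero twisted logarithmic form on
$\Gamma$, with $\beta_B(\Gamma)-2-N\Gamma=G\Gamma$ zeros. It vanishes where
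$\Gamma$ meets $S-\Gamma$. So $\Gamma$ is branching, and $GS$ is at least the
number $s$ of nodes of $S$. The inequality now follows from
\[
GT=2p_a(T)-2+TS-NT,\qquad 1-p_a(B)=\#S-s+\sum_T(1-p_a(T)-TS).
\]
If $T$ is degenerate, then $\CO(N)|_T$ is trivial, and the residues of $\omega$
along the components $\Gamma$ of $T$ are constants $r_\Gamma$. They are not all
zero, since otherwise $\omega|_\Gamma$ would be a regular form on $\SP^1$.
Let $y$ be a rational function of order one along $\Gamma$. The residue theorem
for $(\omega-r_\Gamma\,dy/y)|_\Gamma$ says that
$\sum_{\Gamma'\subset T}r_{\Gamma'}\,\Gamma'\Gamma=0$.
\end{proof}

\begin{proposition}\label{prop:key}
Suppose that $p$ is good for $C$. For a foliation on $(V,D)$ put
$\widehat G=G+\sum(GL_j)L_j$. Then $\widehat GD\ge c-1$ and
$\chi(\widehat G)\ge1$.

If $\chi(\widehat G)=1$, then $c=2$ and $\widehat GD=\widehat GE=1$. Moreover,
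each arm then has one \emph{marked} component $\Gamma$, with
$\widehat G\Gamma=\beta_D(\Gamma)-1$, and its other components have
$\widehat G\Gamma=\beta_D(\Gamma)-2$. In particular $\widehat GQ_j=0$.
\end{proposition}
\begin{proof}
Put $z_j=GL_j=1-NL_j$. By Lemma~\ref{lem:graph}, $z_j\ge0$, with equality exactly
when $L_j\subset S$. Let $u$ be the number of positive $z_j$. Since $p$ is good,
every degenerate tree contains some $L_j$. So $\nu\le u$, and
\[
\widehat GD=GD+2\sum z_j\ge(c-u)-1-u+2u=c-1 .
\]
Also $\widehat GD=2\chi(\widehat G)-2+N\widehat G$ and
$N\widehat G=NG+\sum z_j(1-z_j)\le e(V\setminus D)=1$.
Hence $\chi(\widehat G)\ge1$.

If $\chi(\widehat G)=1$, then $c=2$ and all the estimates are equalities.
So $S\le L_1+L_2$, $z_j\le1$ and $u=\nu\le1$, and $NT=-1$ for every
non-degenerate $T$. If $u=0$, the trees $T$ are $E$ and the four arms, and the
assertion follows. If $u=1$, say $z_1=1$, then $N$ is trivial on $E+Q_1$ and
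$\widehat G=G+L_1$. The assertion then holds with the neighbours of $L_1$ marked.
\end{proof}

Let $\psi:V\to Y$ be a birational morphism which contracts all the $L_j$, and let
$G_Y$ be the direct image of $G$. Write $\widehat G=\psi^*G_Y-\sum z_ie_i$, where
the $e_i$ are the total transforms of the exceptional curves of the other
blow-ups. Then
\begin{equation}\label{eq:push}
\chi(G_Y)=\chi(\widehat G)+\sum z_i(z_i+1)/2\ \ge\ 1 .
\end{equation}
In particular $G_Y$ is effective.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem~\ref{thm1}}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Let $p$ be good for $C$, with $p=0$ or $p>7$. We argue by contradiction.
\emph{Suppose that $2K_V+D$ is effective, or that $p=0$ and a positive multiple
of it is effective.} In this section we construct a minimal model and bound its
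invariants independently of $d$ and $p$. On a blow-down of $V$, the
\emph{boundary} means the direct image of $D$.

\begin{lemma}\label{lem:line}
Every $(-1)$-curve $A\not\subset D$ on $V$ has $AD\ge2$.
\end{lemma}
\begin{proof}
Otherwise $AD=1$. Contract $A$, and then, as long as possible, contract
$(-1)$-curves whose intersection number with the boundary is at most one.
The boundary remains an SNC-tree. No contracted curve meets $L_j$, since its sum
with $L_j$ would be nef and negative on the image of $2K_V+D$. None meets $E$
either: such a curve would lie outside the boundary and miss $Q$, and would be a
plane curve with negative self-intersection.

Now contract $L_1,\dots,L_c$ and call the result $(Y,B)$. We have $p_a(B)=c$, and
$c_2(\Omega(B))\le0$ by \eqref{eq:c2}. The twigs of $B$ are admissible by
\eqref{eq:adj}, and $2(K+B)=(2K+B)+B$ is big. So Lemma~\ref{lem:conn} applies.
Since $\chi(\Omega(B))=1+c-c_2(\Omega(B))\ge3$, some non-zero section of
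$\Omega(B)$ vanishes at a point. For this foliation $N$ is effective, $N\ne0$ and
$NG\le0$, by \eqref{eq:NG}. As $G$ is effective, Lemma~\ref{lem:conn} gives
$G=0$. But then \eqref{eq:push} and Proposition~\ref{prop:key} give $GE=1$.
\end{proof}

\subsection{The minimal model}
Contract $L_1,\dots,L_c$. Then, as long as possible, contract $(-1)$-curves whose
intersection number with the boundary is at most two. Let $\psi:V\to Y$ be the
composite. We call the image of each contracted curve a \emph{center}. Put
\[
B=\psi_*D,\quad K=K_Y,\quad M=2K+B,\quad g=p_a(B),\quad h=\chi(M),\quad\theta=KM .
\]
Every $(-1)$-curve $A$ on $Y$ has $MA\ge1$. We have $g\ge c$ and
\begin{equation}\label{eq:num}
\begin{gathered}
M^2=2h-2+\theta,\qquad MB=2h-2-\theta,\qquad K^2=g-h+\theta,\\
(K+B)^2=g+h-2,\qquad \chi(K+M)=h+\theta .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:psi}
\textup{(i)} The curve $E$ is not contracted, and $E^2+ME\ge0$ on $Y$.

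\textup{(ii)} Each center is a double or triple point of the boundary. It is a
double point if the contracted curve is not in the boundary.

\textup{(iii)} The map $\psi$ is an isomorphism over the twigs of $B$, which are
thus twigs of $D$.
\end{lemma}
\begin{proof}
After the first $c$ contractions, the quantity in (i) equals $2c-4$ by
\eqref{eq:adj}. Later contractions do not lower it. This proves (i).

We prove (ii) and (iii) by induction on the number of contractions. A center on a
twig is a node which disconnects the boundary. Its preimage is a chain containing
a $(-1)$-curve of $V$. That curve is not branching, so it is not in $D$, and $D$
would be disconnected. This proves (iii) at the given stage. Hence the next
contracted curve is not a tip. If it lies outside the boundary and meets it only
once, it avoids the earlier centers, contrary to Lemma~\ref{lem:line}.
\end{proof}

By (ii), $2K_V+D-\psi^*M$ is a sum of total transforms of exceptional curves, and
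$h=K_V(K_V+D)$. In particular
\begin{equation}\label{eq:deg}
\psi^*M\cdot H\le d-6 .
\end{equation}
Lemma~\ref{lem:conn} gives $h=h^0(M)$. The resolution of a double point involves
only double and triple points of the total transform. So \eqref{eq:c2} applies:
\begin{equation}\label{eq:one}
NG\le c_2(\Omega(B))\le e(Y\setminus B)\le1 .
\end{equation}

\begin{lemma}\label{lem:nonzero}
For every foliation on $(Y,B)$, the class $G$ is effective and non-zero, and
$\chi(G)\ge1$. The space $W=H^0(\Omega(B)\otimes K)$ has dimension at least $h$.
\end{lemma}
\begin{proof}
In view of \eqref{eq:push}, for the first assertion we need only exclude $G=0$.
In that case $\chi(\widehat G)=1$ and $z_i\in\{0,-1\}$. Each $e_iD$ is positive
and $\widehat GD=\widehat GE=1$. So $\widehat G$ is a single $e_i$, with
$e_iD=e_iE=1$. Its center $q$ is a double point of the boundary at which $E$ is
smooth, and its exceptional curve lies in $D$. The vector field does not vanish
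at $q$, since otherwise $z_i\ge0$. It preserves the ideal $(y,x^\tau)$ of the
intersection of the two branches at $q$, where $E=\{y=0\}$. Hence $p>0$ divides
$\tau$.

The resolution of $q$ is a chain of $\tau-1$ curves of self-intersection $-2$,
followed by a curve $\Gamma$ which meets both branches. Since $D$ is connected,
all these curves lie in $D$, and the first $\tau-1$ form a $(-2)$-twig of $D$.
This twig has discriminant $\tau$, so $\Gamma$ is not branching in $D$. Thus
$\Gamma$ does not meet $E$ on $V$. It is joined to $E$ by a $(-1)$-curve
$A\not\subset D$, which meets $Q$ only in $\Gamma$.

The twig and $\Gamma$ are the curves of $\tau$ consecutive points, the first of
which is free. The plane curve $\sigma(A)$ has multiplicity one at these points.
By the proximity equalities, its multiplicities at the earlier points are
divisible by $\tau$. Let $a$ be its degree. From $K_VA=A^2=-1$ we get $3a\equiv1$
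and $a^2\equiv-1$ modulo $\tau$. So $\tau$ divides $10$, contrary to $p>7$.

Thus $h^2(\Omega(B)\otimes K)=h^0(\Omega(B)^\vee)=0$, and \eqref{eq:chi} gives
$\dim W\ge h$.
\end{proof}

Let $\Delta$ be the sum of the maximal twigs of $(-2)$-curves in $B$. Put
$M^\flat=M-\Bk\Delta$. A twig of length $r$ contributes $r/(r+1)$ to
$(M^\flat)^2-M^2$. We have $KM^\flat=\theta$.

\begin{lemma}\label{lem:big}
The divisor $M^\flat$ is nef. If $M$ is big, then the following hold.

\textup{(i)} $h^0(K+M)=h+\theta$, $\ \theta\le\max(-1,h-g-1)$, $\ h\ge1$ and
$ME\ge1$.

\textup{(ii)} An effective divisor $A$ with $KA<0$ has $M^\flat A>0$.

\textup{(iii)} If a foliation has $Z$ effective and non-zero, then
$\chi(K+G)\ge1$.
\end{lemma}
\begin{proof}
The negative part of $M$ contains $\Bk\Delta$. If $A$ is a $(-1)$-curve and
$A+\Delta$ is negative definite, then $A\Delta\le1$, so $M^\flat A>0$. Suppose
$M^\flat\Gamma<0$ for a curve $\Gamma$. Then $\Gamma+\Delta$ is negative definite,
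so $\Gamma$ is not a $(-1)$-curve, and hence $\Gamma\subset B-\Delta$. By
\eqref{eq:adj}, $\Gamma$ is a $(-2)$-curve which meets $B-\Delta-\Gamma$ once and
$\Delta$ at most once. This contradicts the definition of $\Delta$.

Let $M$ be big. The above remark on $(-1)$-curves and the index theorem give
(ii). The equality in (i) follows from Lemma~\ref{lem:van}, or from the
Kawamata--Viehweg theorem if $p=0$. If $K^2\ge0$, then $-K$ is effective, and
$\theta<0$ by the index theorem. With \eqref{eq:num} this bounds $\theta$. Then
$h+\theta\ge0$ forces $h\ge1$. If $ME\le0$, then $E^2\ge0$ and $M^\flat E=0$,
which is impossible.

For (iii), we have
\[
\chi(K+Z)\le h^0(K+M)=\chi(K+Z)+\chi(K+G)+ZG-1
\]
and $ZG=NG+\chi(K+G)-\chi(G)$. So $2\chi(K+G)\ge\chi(G)+1-NG\ge1$.
\end{proof}

\subsection{A special foliation}

\begin{proposition}\label{prop:cases}
There exists a foliation on $(Y,B)$, with $Z$ effective and $NG=1$, for which one
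of the following holds.
\begin{enumerate}
\item[\textup{(a)}] $M$ is big, $h=1$, $\theta=-1$ and $G=M$.
\item[\textup{(b)}] $Y$ has a $\SP^1$-fibration whose only singular fiber is
$F=T_1+2A+T_2$. We have $\Delta=T_1+T_2$, $G=T_1+A+T_2$ and $M\sim G+(h-1)F$,
with $h\geq1$.
\item[\textup{(c)}] $M$ is big, $h\ge2$ and $G^2=KG=0$.
\item[\textup{(d)}] $h=2$, $g=4$, $K^2=1$ and $G\sim N\sim M\sim-K$.
\item[\textup{(e)}] $h=4$, $g=2$ and $K+B\sim2G$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Case (1): $M$ is not big.} If $M^\flat\equiv0$, then $\Delta=0$ by
primitivity. So $M\sim0$, $h=1$ and $W\ne0$. Now $Z+G\sim0$ contradicts
Lemma~\ref{lem:nonzero}. Hence $M^\flat\not\equiv0$, and $2\theta=-M^\flat B<0$.
By the Riemann--Roch theorem, $M^\flat\equiv-\theta F/2$ for a fiber $F$ of a
$\SP^1$-fibration. A vertical $(-1)$-curve $A$ has $A\Bk\Delta=MA\ge1$, so it
meets $\Delta$ twice. Thus each singular fiber has the form $T_1+2A+T_2$ with
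$T_i\subset\Delta$. By primitivity, the number $r$ of singular fibers is at most
one. From $(M^\flat)^2=0$ we get $h\ge1$ and $M\sim(h-1)F+r(T_1+A+T_2)$.

The wedge product of two elements of $W$ lies in $H^0(K+M)=0$. So they all define
one foliation, and $h^0(Z)\ge h$. Hence $r=1$ and $0\ne G\le T_1+A+T_2$. The
conditions $\chi(G)\ge1$ and $NG\le1$ leave only (b).

\emph{Case (2): $M$ is big and $h=1$.} By Lemma~\ref{lem:big}, $\theta=-1$ and
$h^0(K+M)=0$. So a non-zero element of $W$ has $Z=0$, by
Lemma~\ref{lem:big}~(iii). This is (a).

\emph{Case (3): $M$ is big and $h\ge2$.} We use an argument of Schwarzenberger
\cite{S}. We have
$\chi(\mathcal{E}nd\,\Omega(B))=4+c_1^2-4c_2\ge g+h-2\ge2$. So there is a
non-scalar endomorphism of $\Omega(B)$ or a non-zero map
$\Omega(B)\to\Omega(B)\otimes K$. The former has rank one after subtracting an
eigenvalue. The latter is nilpotent, as $h^0(K)=h^0(2K)=0$. Taking the kernel, we
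obtain a foliation such that $\Omega(B)=\CO(N)\oplus\CO(G)$, or $N-G$ is
effective, or $Z-G$ is effective. We claim that we can arrange
\begin{equation}\label{eq:alt}
G^2\le0,\qquad\text{or}\qquad K+B\sim2G\ \text{ and }\ G^2=1 .
\end{equation}

In the split case both summands are effective by Lemma~\ref{lem:nonzero}, and we
may interchange them. So \eqref{eq:alt} follows from $NG\le1$ and the index
theorem. In the other two cases suppose $G^2>0$.

If $N-G$ is effective, then $g\ge\chi(2G)$ and $h\ge\chi(K+2G)$. Adding these, we
get $(K+B)^2\ge4G^2$. Hence $G^2+1\ge G(K+B)\ge2G^2$, which gives \eqref{eq:alt}.

If $Z-G$ is effective, then $h\ge\chi(2G)$ and $h+\theta\ge\chi(K+2G)$. So
$M^2\ge4G^2$, and $G^2+NG+KG=GM\ge2G^2$. As $\chi(G)\ge1$, this forces $KG=G^2$.
Therefore $h+\theta\ge3G^2+1$. If \eqref{eq:alt} fails, then
$(K+B)^2G^2\le(G^2+1)^2$ gives $g+h-2\le G^2+2$. So $h\le G^2+2$, and
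$\theta\le G^2-1$ by Lemma~\ref{lem:big}~(i). This is a contradiction, and
\eqref{eq:alt} is proved.

Suppose $G^2\le0$. Then $\chi(K+G)=G^2+2-\chi(G)\le1$, so
$\chi(Z)=h+1-NG-\chi(K+G)\ge1$. As $N$ or $Z$ is already known to be effective
and non-zero, $Z$ is effective. If $Z=0$, then $\theta=-NG\ge-1$ and
$G^2=M^2>0$. So $Z\ne0$, and Lemma~\ref{lem:big}~(iii) gives $G^2=KG=0$.
Finally $NG=G(K+B)>0$ by the index theorem. This is (c).

Suppose $K+B\sim2G$ and $G^2=1$. Then $g=2\chi(G)$, $h=2\chi(Z)$ and $g+h=6$.
So $Z$ is effective. If $h=4$ we have (e). If $h=2$, then $K+M\sim2Z$ is
effective, so $\theta=-1$. Then $M^2=MG=1$, and we have (d).
\end{proof}

In the cases (a), (b), (c) we have $\chi(G)=GB=1$. So $\widehat G=\psi^*G$, and
the second part of Proposition~\ref{prop:key} applies. In particular $c=2$.
In these cases we also have
\begin{equation}\label{eq:N2}
N^2=g+h-4-G^2\ge g-2 .
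\end{equation}

\begin{lemma}\label{lem:bound}
In the case \textup{(b)}, $h\le9$. In the case \textup{(c)}, $h\le3$, and either
$\theta=-1$ or $(h,g,\theta)=(3,2,0)$.
\end{lemma}
\begin{proof}
(b) Suppose $h\ge4$. Let $\Gamma_i$ be the neighbour of $T_i$ in $D$. By
Section~\ref{sec:res}, $\Gamma_1\ne\Gamma_2$, and so $A\not\subset B$. The third
point of $A\cap B$ lies on $E$, since $GE=1$. So $\Gamma_1,\Gamma_2$ are the only
horizontal components of $Q$, and they are sections. They are also the only
components of $Q$ on which $\widehat G$ is positive. Hence a block which is not
the last one of its cusp consists of the point of $\Gamma_1$ or of $\Gamma_2$
alone.

We have $(2K_V+D)\Gamma_i\ge M\Gamma_i=h$. So the four points following the point
of $\Gamma_i$ are proximate to $\Gamma_i$. Three of them are consecutive
satellite points, and thus belong to the last block. Suppose that
$\Gamma_1,\Gamma_2$ are the curves of the $m$-th and the $m'$-th point of one
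cusp, with $m<m'$. The $(m'-1)$-st point is free, so $m'\le m+2$. Then the
$(m+4)$-th point is proximate to three curves, which is absurd.

So each cusp carries one $\Gamma_i$, and all the points preceding it are free.
The image of the fibration is therefore a plane pencil whose base points have
multiplicity at most two. From $F^2=0$ and $KF=-2$, its degree is at most $5$ and
it has at most $13$ base points. So the number $f$ of free points of $\sigma$ is
at most $15$. On the other hand \eqref{eq:sat} gives $h=K_V(K_V+D)=5-f-(C')^2$,
while $-(C')^2-2=(2K_V+D)E\ge ME=2h-1$. Hence $h\le f-6\le9$.

(c) Since $K+G$ is effective, $h+\theta\ge h^0(Z)\ge h-1$. So $\theta\ge-1$ and
$M^2\ge2h-3$. If all tips of $D$ were marked, the arms would be chains and
$\widehat G$ would be orthogonal to every component of $Q$. It would then be a
multiple of $H$, contrary to $\widehat GE=1$. So $B$ has a component $T$ with
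$GT=-1$. Put $b=-T^2>0$. By adjunction $NT\ge0$ and $MT\ge b-3$. The effective
$\SQ$-divisor $G^*=G-T/b$ satisfies
\[
(G^*)^2=1/b,\qquad G^*N\le1,\qquad G^*M\le3/b ,
\]
because $GM=1$. By the index theorem, $N^2\le b$ and $M^2\le9/b$. Hence
$(h-2)(2h-3)\le9$, that is, $h\le3$. The rest follows from
Lemma~\ref{lem:big}~(i).
\end{proof}

\subsection{The constant $p_0$}
Since $NG=1$, \eqref{eq:one} gives $e(Y\setminus B)=1$. So each contracted curve
outside the boundary meets it in two distinct smooth points, and avoids the
earlier centers. These curves are disjoint $(-1)$-curves $A_1,\dots,A_n$ on $V$,
which miss the $L_j$. The divisor $D'=D+\sum A_i=\psi^{-1}(B)$ is an SNC-divisor
with $p_a(D')=n$ and $e(V\setminus D')=1$. If $t\ge c$ is the number of triple
centers, then $g=n+t$.

We have bounded $h$ and $\theta$ by absolute constants. By \eqref{eq:num} and
$K^2\le9$, the numbers $g$, $\rho(Y)$ and $\#B=\rho(Y)+n$ are bounded as well.
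Each component $\Gamma$ of $B$ has $M\Gamma\ge-1$, and $MB$ is bounded. So
$\Gamma^2$ is bounded by \eqref{eq:adj}. Let $\overline D$ be the total transform
of $B$ on its minimal resolution to normal crossings. It follows that there are
finitely many possibilities for the intersection matrix of $\overline D$.
\emph{We take $p_0\ge7$ larger than twice the absolute value of every minor of
these matrices.}

The divisor $D'$ arises from $\overline D$ by blowing up nodes. So a tree cut out
of $D'$ by branching components is the preimage of a point or of a tree in
$\overline D$. Blow-ups preserve discriminants. Hence, for $p=0$ or $p>p_0$,
every degenerate tree of $D'$ has discriminant zero in $\SZ$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem~\ref{thm1} --- continued}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
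We now assume $p=0$ or $p>p_0$, and exclude the cases (a)--(e).

\subsection{The case $n\ge1$}
Here $g\ge3$, so (e) does not occur. Let $e_i$ now run over the total transforms
of all the exceptional curves of $\psi$, with $e_j=L_j$ for $j\le c$. Let
$\mu_i\in\{2,3\}$ be the multiplicity of the boundary at the center of $e_i$.
Take a foliation with $NG=1$ and $Z$ effective, and let $N',G',Z'$ be its classes
on $(V,D')$. Write $G'=\psi^*G-\sum z_ie_i$. Then
\[
N'=\psi^*N-\sum(\mu_i-2-z_i)e_i,\qquad 1\ge N'G'=1+\sum z_i(z_i+2-\mu_i).
\]
So $z_i=0$ at double centers and $z_i\in\{0,1\}$ at triple centers. Moreover
$N'G'=1$, so that $\CO(N')$ is a subbundle. With $y=\sum z_i$ we get
\begin{equation}\label{eq:prime}
G'D'=GB-2y,\qquad N'^2=N^2-t+y,\qquad Z'=\psi^*Z+\sum(3-\mu_i+z_i)e_i .
\end{equation}
Thus $Z'$ is effective and $N'H\ge3$.

We apply Lemma~\ref{lem:graph} to $D'$. Since $N'H>0$, we have $S\ne0$.
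A degenerate tree is not negative definite, so it contains $E$ or some $A_i$.
Hence $\nu\le n+1$, and $\nu\le n$ if $S$ contains all the $L_j$. A degenerate
tree also supports a non-zero nef divisor orthogonal to $N'$. So the index
theorem gives:
\begin{equation}\label{eq:nef}
\text{if $\nu\ge1$, then $N'^2\le0$, with equality only if $N'$ is nef.}
\end{equation}

\begin{lemma}\label{lem:two}
Let $c=2$. Then $D'-L_2$ is not a disjoint union of two trees $E+Q_1$ and $T$,
both of discriminant zero.
\end{lemma}
\begin{proof}
Otherwise both are negative semidefinite, and their primitive null divisors
$F_1,F_2$ are proportional. As $Q_1$ has discriminant one, $E$ has coefficient
one in $F_1$. So $F_1L_2=1$, and $F_2\sim mF_1$ with $m=F_2L_2$. The tree $T$
meets $L_2$ twice, so $2\le m<p_0$. Thus $mF_1$ is a multiple fiber of a
fibration, with $m\ne0$ in $k$. Then $\CO_{F_1}(F_1)$ has order $m$. This is
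impossible, because $\Pic^0F_1$ is unipotent for a divisor supported on a tree of
rational curves.
\end{proof}

\begin{lemma}\label{lem:loop}
Let $c=2$ and $n\ge1$. There is no integer $u\ge z_1+z_2$ with $G'D'=1-2u$ and
$N'^2\ge n-2$.
\end{lemma}
\begin{proof}
Suppose that there is one. Then $1-2u\ge\#S+n-1-\nu$. If $u\ge1$, then $u=1$,
$\#S=1$ and $\nu=n+1$. We may assume $S=L_2$. Each degenerate tree contains
exactly one of $E,A_1,\dots,A_n$. One of them is $E+Q_1$, and another meets $L_2$
twice. This contradicts Lemma~\ref{lem:two}.

So $u=0$. Then $S=L_1+L_2$ and $\nu=n$, and each degenerate tree contains one
$A_i$. The other $5-2n$ connected components $T$ of $D'-S$ are arms or $E$, and
they have $N'T=-1$. So $N'$ is not nef. By \eqref{eq:nef}, $n=1$ and $N'^2=-1$.
From $(K_V+D')D'=0$ we get $N'D'=-1$ and $K_VN'=1$.

Let $T_0$ be the degenerate tree and $T_1,T_2,T_3$ the others. The latter are
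negative definite, since $E^2\le-1$ by \eqref{eq:adj}. Let $\Gamma_i\subset T_i$
be the component with $N'\Gamma_i=-1$, and put $b_i=-\Gamma_i^2$. Let $R_i$ be
the $\SQ$-divisor on $T_i$ which is numerically equal to $N'$ on $T_i$. It is
effective, and its coefficient at $\Gamma_i$ is $c_i=-R_i^2$. We have
$b_ic_i\ge1$, with equality only if $T_i=\Gamma_i$. Put $N^*=N'-R_1-R_2-R_3$.

The $\rho(V)-1$ components of $D'-S$ are numerically independent. Indeed, a
relation would be supported on $T_0$ and would involve $E$. But if
$E\subset T_0$, then one of $L_1,L_2$ meets $T_0$ only in $E$, so no such
relation exists. It follows that $T_0$ supports a nef divisor $F\ne0$ with
$F^2=0$, and that $N^*\equiv\lambda F$. In particular $c_1+c_2+c_3=1$.

We claim $\lambda>0$. Put $r_i=R_iS$. If $T_i$ is an arm at $L_j$, then
$r_i^2-c_i=(R_i+r_iL_j)^2<0$. If $T_i=E$, then $r_i^2=4c_i^2\le2c_i$. By the
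Cauchy--Schwarz inequality, $\sum r_i<2$. So $N^*S>0$, as claimed.

Since $K_VF=Z'F\ge0$, we obtain
\[
1\ \ge\ K_VN'-\lambda Z'F=\sum K_VR_i\ \ge\ \sum(b_i-2)c_i\ \ge\ 1 .
\]
So $T_i=\Gamma_i$, $\sum1/b_i=1$ and $Z'F=0$.

Suppose $b_i=2$ for some $i$, and say $\Gamma_i$ meets $L_2$. Then
$Z'\Gamma_i=-1$ and $Z'L_2=0$. So $Z'$ contains $\Gamma_i$ and $L_2$, and hence
$FL_2=0$. Therefore $E+Q_2=L_2+\Gamma_1+\Gamma_2+\Gamma_3$, which has
discriminant zero. This contradicts Lemma~\ref{lem:two}, with the cusps
interchanged.

So all $b_i=3$. The arms of a cusp have coprime discriminants. Thus the
$\Gamma_i$ are $E$ and one arm of each cusp. Then $3N^*-E$ is orthogonal to $Q$,
so it is a multiple of $H$. It is also orthogonal to $F$, so it is zero. This
gives $E^2=0$, a contradiction.
\end{proof}

By \eqref{eq:N2} and \eqref{eq:prime}, Lemma~\ref{lem:loop} with $u=y$ excludes
(a), (b) and (c).

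Consider (d), where $GB=3$ and $n+t=4$. Since $K+M\sim0$,
Lemma~\ref{lem:big}~(iii) shows that every non-zero $\omega\in W$ has $Z=0$.
Hence independent elements of $W$ have non-zero wedge product. By
\eqref{eq:prime}, $\omega$ is a section of
\[
\mathcal E=\Omega(D')\otimes\CO\Bigl(K_V-\sum_{\mu_i=2}e_i\Bigr),
\]
and it vanishes exactly along $\sum z_ie_i$. We have
$\det\mathcal E=\sum_{\mu_i=3}e_i$. So at any given point of this divisor, some
non-zero $\omega\in W$ vanishes.

\emph{Case (1): $n=1$, $c=2$.} Let $\omega$ vanish at a general point of the curve
of the third triple center. Then $y\ge z_1+z_2+1$ and $N'^2=y-2\ge-1$. This
contradicts Lemma~\ref{lem:loop} with $u=y-1$.

\emph{Case (2): $n=1$, $c=3$.} The residue of a section of $\mathcal E$ along
$A_1$ is a constant. Choose $\omega\neq0$ for which it is zero. As $\omega$ does
not vanish along $A_1$, its class $\widehat G$ on $(V,D)$ is $\psi^*G-A_1$. So
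$\widehat GD=1<c-1$, contrary to Proposition~\ref{prop:key}.

\emph{Case (3): $n=2$, $c=2$.} Choose $\omega$ with $z_1=1$.
Lemma~\ref{lem:graph} gives $\nu\ge1$. We have $N'=\psi^*M-(1-z_2)L_2$ and
$N'^2=z_2$. By \eqref{eq:nef}, $z_2=0$ and $N'$ is nef. Since $N'D'=1=N'L_2$, the
class $N'$ is orthogonal to every component of $D-L_2$. Let $F_1$ be the divisor
on $E+Q_1$ which is orthogonal to $Q_1$ and has coefficient one at $E$. Then
$N'-F_1$ is orthogonal to $Q$ and to $N'$, so it is zero. Thus $N'H=d$, contrary
to \eqref{eq:deg}.

\subsection{The case $n=0$}
Now $Y$ is obtained from $\SP^2$ by $9-K^2$ of the blow-ups of $\sigma$. Over each
cusp, $\psi$ undoes the final run of points at which the reduced total transform
has multiplicity at most three. Put $Q_j'=\psi_*Q_j$. By \eqref{eq:sat},
\begin{equation}\label{eq:MQ}
MQ_j'=\max(s_j-2,0),
\end{equation}
because $Q_j'=0$ if $s_j=1$, and otherwise $2K_V+D-\psi^*M$ is orthogonal to the
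divisor $Q_j$.

\medskip\noindent\emph{The case \textup{(d)}.}
As $M=-K$, there is no $(-2)$-tip. So $M$ is nef, and $Y$ has no curve with
self-intersection below $-2$. Hence each $Q_j'$ has at most two components.
Since $MB=3$, at most three $Q_j'$ are non-zero. This contradicts $K^2=1$.

\medskip\noindent\emph{The cases \textup{(c)} and \textup{(e)} with $g=2$.}
Each cusp has a single triple center. So either it is $(2)$ and $Q_j'=0$, or its
last three points are a satellite point of multiplicity two, a free point and a
satellite point. In the second situation the cusp has at least two blocks, and
all its points blown up on $Y$ have even multiplicity. Moreover $E$ is simply
tangent to $Q_j'$, and one arm contains two tips of $B$.

By the genus formula, at most one cusp is $(2)$. So $B$ has a tip, on which $K+B$
has degree $-1$. This excludes (e).

In (c), $GE=1$ shows that $d$ is odd. So $E^2\equiv1\pmod4$ on $Y$. We also have
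$1\le ME\le MB\le5$ by \eqref{eq:MQ} and Lemma~\ref{lem:bound}.

Suppose that one cusp is $(2)$. Then $E^2=2-ME$ by \eqref{eq:adj}. If $ME=1$, the
index theorem gives $E\sim M$, contrary to \eqref{eq:deg}. If $ME=5$, then $h=3$,
$\theta=-1$ and $K^2=-2$. By \eqref{eq:MQ} the other cusp is $(4_9,2_2)$. This
gives $d^2=149$, which is absurd.

Suppose that no cusp is $(2)$. Then $E^2=-ME=-3$. If $h=2$, then $MB=3$ and
$K^2=-1$. The cusps are $(4_r,2_2)$ and $(4_{6-r},2_2)$, and $d^2=109$, which is
absurd. If $h=3$, each cusp has an unmarked tip $T_j$ of $B$. Put $b_j=-T_j^2$,
$w=1/b_1+1/b_2$ and $G^*=G-T_1/b_1-T_2/b_2$. Then $(G^*)^2=w$ and $G^*M=3w-1$.
Since $M^2\ge3$, we get $3w-1\ge\sqrt{3w}$, and so $b_1=b_2=2$. Now
$(G^*)^2=G^*N=N^2=1$. Hence $N\equiv G^*$, contrary to primitivity.

\medskip\noindent\emph{The case \textup{(c)} with $g\ge3$.}
Here $\theta=-1$. The effective class $X=K+G$ has $XM=0$ and
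$X^2=KX=K^2=g-h-1$. By the index theorem, either $X=0$ or $g=h=3$.

If $X=0$, then $G=-K$ and $K^2=0$. From $GQ_j'=0$ we see that a non-zero $Q_j'$
involves exactly one satellite point. So it contains a $(-3)$-curve.
Proposition~\ref{prop:key} gives $\Gamma^2\ge\beta_D(\Gamma)-4$ for the components
of $Q_j'$. Thus the $(-3)$-curve is a tip of $D$, and no $(-2)$-curve of $Q_j'$ is
branching in $D$. The satellite point is therefore the third one, and it is the
last one blown up on $Y$. So there are at most six blow-ups, contrary to $K^2=0$.

If $g=h=3$, then $KX=-1$. By Lemma~\ref{lem:big}~(ii), $X\Bk\Delta<0$. So some
$(-2)$-tip $T$ of $B$ has $GT=-1$ and $NT=0$. Then $(2G-T)^2=(2G-T)N=N^2=2$. Hence
$N\sim2G-T$ and $K+B\sim3G-T$. Reducing modulo three, we see that $T$ is the only
tip of $B$, and that its neighbour has $\beta_B\ne2$. The curve $E$ meets the tree
$Q_j'$ in a single point, and every end of this tree other than $T$ passes through
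that point. If two ends do so, then $\#Q_j'=2$. Otherwise $\#Q_j'\le1$, or $Q_j'$
is a chain starting at $T$ whose second and last members pass through that point.
So $\#Q_j'\le3$, contrary to $K^2=-1$.

\medskip\noindent\emph{The case \textup{(a)}.}
We have $MQ_j'=0$, so $s_j\le2$. The class $M$ has degree $m=d-6$. Its
multiplicities at the points blown up on $Y$ are as follows.
\begin{center}
\begin{tabular}{l|l|c}
Cusp & Multiplicities of $M$ & Components of $\Delta$\\ \hline
$(2_r)$, $(3)$, $(3,2)$ & none & $0$\\
$(3_r)$, $(3_r,2)$, $r\ge2$ & $(0,1_{r-1})$ & $r-1$\\
$(4_r,2_l)$ & $(1,2_{r-1},0,1)$ & $r$
\end{tabular}
\end{center}
Let $v_1$ and $v_2$ be the numbers of 1's and of 2's. From $M^2=KM=-1$ we get
\[
(m,v_2,v_1)=(1,0,2),\ (2,0,5),\ (3,1,6),\ (4,3,5)\ \text{ or }\ (5,6,2).
\]
If $m=1$, then $\#\Delta\le2$, and $M$ is not big. If $m=3$ or $4$, the cusps begin
with $(4_2,2_2)$, $(3_5)$ or with $(4_4,2_2)$, $(3_4)$. Both violate the genus
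formula.

If $m=5$, the genus formula gives the data $\{(4_7,2_2),(2)\}$. Then $K^2=0$, and
$E\subset Y$ is a cuspidal curve of arithmetic genus one with $E^2=1$. It meets
$Q_1'$ only at a smooth point $P$, where it is tangent to the $(-1)$-curve
$\Gamma\subset Q_1'$. The restriction map $\Pic Y\to\Pic E/\SZ P\cong(k,+)$ kills
$K+E$ and the components of $Q_1'$. So it kills $8H$, and hence it is zero. Thus a
member $R$ of $|-K|$ passes through $P$; it does not contain $E$. It contains the
$(-3)$-curve of $Q_1'$, which meets $\Gamma$ away from $P$. As $R\Gamma=1$, it
contains $\Gamma$. Then $RE\ge2$, whereas $RE=E^2=1$.

Let $m=2$. Suppose that a cusp begins with $(3_5)$, or that the cusps begin with
$(3_4)$ and $(4)$. The class $A$ of a conic through these five points has $KA=-1$
and $M^\flat A\le MA=0$, contrary to Lemma~\ref{lem:big}~(ii). By the genus
formula, only an octic with data $\{(3_4),(3_3)\}$ remains.

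Choose a parameter $\xi$ on this octic with the cusps at $0$ and $\infty$. Their
semigroups are $\langle3,13\rangle$ and $\langle3,10\rangle$. The two tangent
lines and the line through both cusps restrict to $x=\xi^6a$, $y=b$ and
$z=\xi^3q$. Here $a,b,q$ are quadratic polynomials with non-zero constant terms.
After scaling $x$, we have $\xi^3\mid ab-q^2$. Similarly
$\deg(ab-\lambda q^2)\le1$ for some $\lambda\neq0$, and $\lambda\ne1$ because $C$
is not a conic. So $q^2$ has no term in $\xi^2$. We may normalize
\[
q=\xi^2+2\xi-2,\qquad ab=\lambda(\xi^4+4\xi^3)-8\xi+4 .
\]
Some conic $xy-z^2-\mu xz$ has order greater than $9$ at $0$, hence at least $12$.
This means $(\lambda-1)(\xi+4)\equiv\mu aq\pmod{\xi^3}$. So $a$ is proportional to
$7\xi^2+5\xi+4$. Put $\eta=7\xi$. Modulo $a$ we have
$7^4(\xi^4+4\xi^3)\equiv71\eta+4004$, and this must be proportional to $7-2\eta$.
Hence $8505=3^5\cdot5\cdot7$ vanishes in $k$, a contradiction.

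\medskip
All cases are now excluded, which proves the assertions of Theorem~\ref{thm1} on
$2K_V+D$. If $H^2(T_V(-\log D))\ne0$, then Serre duality gives a foliation on
$(V,D)$ with $Z$ effective. Contract $L_1,\dots,L_c$. By \eqref{eq:push}, the
direct image of $Z+G=2K_V+D$ is effective. Since $2K_V+D$ is the pull-back of this
image, we have a contradiction. So $H^2(T_V(-\log D))=0$. Together with
$H^2(\CO_V)=0$, this implies for $p>0$ that $(V,D)$ lifts to the ring of Witt
vectors of $k$ (see \cite{KN}). \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs of Theorems~\ref{thm2} and \ref{thm3}}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{proof}[Proof of Theorem~\ref{thm2}]
If $p>0$, lift $(V,D)$ and contract the lift of $Q$. The result is a deformation
of $\SP^2$, hence $\SP^2$. So there is a curve in characteristic zero with the same
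weighted graph $D$. By the Lefschetz principle we may assume $k=\SC$. Since
$(C')^2\ne0$, the complement is of log general type, by \cite[Theorem~1]{T1} for
$c=2$ and by \cite{W} for $c\ge3$. By Theorem~\ref{thm1}, no multiple of $2K_V+D$
is effective.

By \cite[Theorem~1.2]{PP2} and \cite[Theorem~1.3]{PP1}, a complex curve with these
two properties and at least two cusps has one of the types
\[
\mathcal D,\ \mathcal C,\ \mathcal A,\ \mathcal B,\ \mathcal E,\ \mathcal F,\
\mathcal G,\ \mathcal H,\ \mathcal J,\ \mathcal I,\ \mathcal{FZ}_1,\
\mathcal{FZ}_2,\ \mathcal{FE},\ \mathcal Q_3,\ \mathcal Q_4
\]
defined there. Their multiplicity sequences are those of rows 1--15, in this
order.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
(i) The curve $y^p=x^{p-1}+x$ is parametrized bijectively by
$(\xi^p,\xi^{p-1}+\xi)$ and is smooth at infinity. Its singular points lie over
the $p-2$ roots of $x^{p-2}=1$.

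(ii) Let $p=13$, and let $C$ be the image of
\[
x=\xi^6(1-2\xi-2\xi^2),\qquad y=10+2\xi+\xi^2,\qquad z=\xi^3(7-5\xi+4\xi^2).
\]
These polynomials have no common root. One checks that
\[
z^2-x(y+10z+6x)=2\xi^{15}(\xi+2).
\]
The left-hand side defines a smooth conic. The parameters $0$ and $-2$ have
different images and the zero at $-2$ is simple. So the map is birational and
$d=8$. The branch at $\xi=0$ has multiplicity three and contact $15$ with the
conic. The branch at $\xi=\infty$ has multiplicity three and contact $6$ with the
line $y=0$. Their multiplicity sequences thus begin with $(3_5)$ and $(3_2)$.
These account for the whole arithmetic genus $21$, so the numerical data is
$\{(3_5),(3_2)\}$.

The arms have discriminants $3,16,3,7$, and $(C')^2=-5$. Hence $13$ is good for
$C$. By \eqref{eq:sat}, $\chi(2K_V+D)=K_V(K_V+D)=1$. So $2K_V+D$ would be effective
on any lift, which contradicts Theorem~\ref{thm1} for $p=0$.
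\end{proof}

\end{document}
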